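# Equilibrium fluctuations of a hard-sphere gas on logarithmic time scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider hard spheres of diameter $\varepsilon$ at equilibrium on the torus $\mathbb T^d$, $d\ge2$, in the Boltzmann–Grad limit. We prove that the covariance of the fluctuation field follows the linearized Boltzmann equation during $c|\log\varepsilon|$ mean free times. Earlier results were limited to a fractional power of $\log|\log\varepsilon|$. For $d\ge3$ our error is $\varepsilon^{1-\eta}$, which is optimal up to the arbitrarily small loss $\eta$. We also prove that the finite-dimensional laws are Gaussian, on the same time scale and with the same accuracy. The proof studies the effect on the flow of inserting one or two particles, and controls it by closed linear inequalities.

## 1. Introduction

### 1.1 Setting

Fix $d\ge2$. Write $z=(x,v)\in\mathbb D=\mathbb T^d\times\mathbb R^d$, and put
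$$M(v)=(2\pi)^{-d/2}e^{-|v|^2/2},\qquad m(dz)=M(v)\,dx\,dv .$$
The scalar product and norm of $L^2(m)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$. The spheres have diameter $\varepsilon$ and activity
$$\mu=\alpha\varepsilon^{1-d},\qquad 1\le\alpha\le|\log\varepsilon| .$$
The mean free time is of order $1/\alpha$. The usual Boltzmann–Grad scaling is $\alpha=1$.

A *configuration* $\omega$ is a finite subset of $\mathbb D$, identified with its counting measure. Thus $\omega+z$ is $\omega$ with $z$ inserted, and $\omega(g)=\sum_{z\in\omega}g(z)$. Let $\lambda$ be the measure equal to $\mu^nm^{\otimes n}/n!$ on $n$-point configurations. The grand canonical Gibbs measure $\mathbb P$ is the normalized restriction of $\lambda$ to non-overlapping configurations. It is invariant under the hard-sphere flow $\Phi_t$. The fluctuation field is
$$\zeta_t(g)=\mu^{-1/2}\big((\Phi_t\omega)(g)-\mathbb E\,\omega(g)\big).$$

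For $v,v_*\in\mathbb R^d$ and $\nu\in\mathbb S^{d-1}$ put
$$b=((v_*-v)\cdot\nu)_+,\qquad v'=v+((v_*-v)\cdot\nu)\nu,\qquad v_*'=v_*-((v_*-v)\cdot\nu)\nu .$$
The linearized Boltzmann operator is $\mathcal L=-v\cdot\nabla_x+\alpha\mathcal C$, where
$$\mathcal Cg(x,v)=\int b\,M(v_*)\big[g(x,v')+g(x,v_*')-g(x,v)-g(x,v_*)\big]\,d\nu\,dv_* .$$
It generates a contraction semigroup on $L^2(m)$.

### 1.2 Previous results

Using Lanford's method [14], van Beijeren, Lanford, Lebowitz and Spohn [2] proved for short times that
$$\mathbb E[\zeta_0(g)\zeta_t(h)]-\langle e^{t\mathcal L}g,h\rangle\longrightarrow0. \tag{1.1}$$
Bodineau, Gallagher and Saint-Raymond [3] reached long times for $d=2$.

For $d\ge3$, Bodineau, Gallagher, Saint-Raymond and Simonella [4, Theorem 1.1] proved (1.1) for all fixed $t$, and for $t=o((\log|\log\varepsilon|)^{1/4})$ when $\alpha=1$. Their error bound, as stated in [6], is of order $(\alpha t)^{3/2}(\log|\log\varepsilon|)^{-1/4}$. Le Bihan [15] gave another proof, with the stated range $t=o((\log|\log\varepsilon|)^{1/3})$. The Gaussian limit was proved in [5], for times up to order $\log\log|\log\varepsilon|$. Fluctuating hydrodynamics was derived in [6] for $\alpha\le\log\log\log\mu$.

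Out of equilibrium, Deng, Hani and Ma [9, 10] derived the nonlinear Boltzmann equation for long times. On the torus, for $d=2,3$, their range is $\alpha t\ll(\log|\log\varepsilon|)^{1/2}$ and their error is a small power of $\varepsilon$. For $d\ge4$, the preprint [12] states the range $t=O(\log|\log\varepsilon|)$ with error $\varepsilon^{1/(400d)}$. The preprint [17] gives a nonequilibrium central limit theorem on fixed time intervals.

To my knowledge, no earlier result on (1.1) goes beyond the scale $\log|\log\varepsilon|$.

### 1.3 New results

For real Borel functions on $\mathbb D$ set
$$\|h\|_{*}=\sup_{x,v} e^{-|v|}|h(x,v)|,\qquad \|g\|_{**}=\|g\|_*+\sup_{x\ne y,\,v}e^{-|v|}\frac{|g(x,v)-g(y,v)|}{|x-y|}.$$
Let $\kappa=1$ if $d\ge3$, and $\kappa=\frac12$ if $d=2$.

**Theorem 1 (covariance).** *For every $\eta>0$ there are $c,\varepsilon_0>0$, depending only on $d$ and $\eta$, such that for $\varepsilon<\varepsilon_0$, $1\le\alpha\le|\log\varepsilon|$ and $0\le \alpha t\le c|\log\varepsilon|$,*
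$$\big|\mathbb E[\zeta_0(g)\zeta_t(h)]-\langle e^{t\mathcal L}g,h\rangle\big|\le\varepsilon^{\kappa-\eta}\,\|g\|_{**}\|h\|_* .$$
*Moreover, for some $c=c(d)>0$ and all $g,h\in L^2(m)$, the convergence (1.1) holds uniformly over this range of $\alpha$ and $t$.*

**Theorem 2 (Gaussian laws).** *The constants $c,\varepsilon_0$ can be chosen so that the following also holds. Let $0\le t_1<\dots<t_\ell\le c|\log\varepsilon|/\alpha$ and $\sum_j\|g_j\|_{**}\le|\log\varepsilon|$. Then*
$$\Big|\mathbb E\,e^{i\sum_j\zeta_{t_j}(g_j)}-\exp\Big(-\frac12\sum_j\|g_j\|_2^2-\sum_{j<k}\langle e^{(t_k-t_j)\mathcal L}g_j,g_k\rangle\Big)\Big|\le\varepsilon^{\kappa-\eta}.$$

The exponential is the characteristic function of the stationary solution of the fluctuating Boltzmann equation.

For $d\ge3$ the exponent $\kappa=1$ in Theorem 1 cannot be increased (Section 7.4). The diffusive scaling $t=\alpha\tau$, with $\tau$ bounded, is covered whenever $\alpha=o(|\log\varepsilon|^{1/2})$. The results concern equilibrium only. I do not claim that the time range, or the exponent for $d=2$, is optimal.

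### 1.4 Method

Inserting a particle $z$ creates a perturbation $\Phi_t(\omega+z)-\Phi_t\omega$. Molecular chaos follows if the perturbations created by the two particles of a collision stay small and simply add up. Two facts allow us to prove this.

1. Collisions are binary. Hence perturbations that add up in pairs add up jointly (Lemma 3.1), and we never have to restart from more than two inserted particles.
2. After a short time step, we remove the few particles involved with the insertion. The law of the remaining gas is bounded above by $\mathbb P$, which is invariant. The estimate can therefore be restarted.

These facts give linear inequalities whose solutions grow like $e^{C\alpha t}$.

Several tools are borrowed. Time steps that are a power of $\varepsilon$, bounded clusters with a billiard bound on their collisions, and integration by rigid motions of clusters come from [4]. Discrete derivatives with respect to initial data were used for mean-field dynamics by Duerinckx [11]. The picture of a perturbation spreading from collision to collision is familiar in physics [18].

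## 2. Preliminaries

### 2.1 Conventions

Fix $a\in(0,1/10)$ and set
$$\delta=\varepsilon^a,\qquad V=|\log\varepsilon|,\qquad \varrho=V^2\varepsilon,\qquad\gamma=\lceil2d/a\rceil,\qquad T=c|\log\varepsilon|/\alpha .$$
Constants $C$ depend only on $d$ and $a$, and $\varepsilon$ is small depending on $d$ and $a$. We choose $c\in(0,1]$ so that $e^{C\alpha T}\le1/\delta$ for each of the finitely many constants $C$ that occur in such an exponential below.

We use two kinds of inequality.

* $A\lesssim B$ means $A\le V^CB$.
* $A\preceq B$ means $A\le\delta^{-C_d}B$, where $C_d$ depends **only on $d$**. We write $\mathcal O(B)$ for a quantity whose modulus is $\preceq B$.

The first implies the second. It suffices to prove the theorems with errors $\mathcal O(\varepsilon^\kappa)$, and then to take $a$ small in terms of $d$ and $\eta$. Note that $\varepsilon+\mu^{-1/2}\le2\varepsilon^\kappa$.

### 2.2 The flow

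We take the flow right-continuous, and name particles by their initial states. A *Galilean motion* adds the same $(q,u)\in\mathbb D$ to all points of a configuration. It adds $(q+tu,u)$ to the states at time $t$.

Call a non-overlapping configuration *good* if its initial contacts are outgoing and its forward flow exists for all times, with locally finitely many collisions, none grazing, and no sphere ever touching two others at once. Almost every non-overlapping configuration is good [1].

Let $\mathcal R$ be the set of configurations that are good and remain so after any finite sequence of the operations "flow for some time" and "delete some particles". A deletion can be postponed slightly without affecting the other particles, so it suffices to test rational deletion times. By Liouville's theorem, $\mathcal R$ therefore contains almost every non-overlapping configuration. It is stable under both operations and under Galilean motions.

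We use the theorem of Burago, Ferleger and Kononenko [7]: the number of collisions of $n$ equal hard balls in $\mathbb R^d$ is bounded in terms of $n$ and $d$. Let $K$ be such a bound for $n\le\gamma+2$, and put
$$k_0=4K+1,\qquad\theta=k_0\delta .$$
The bound $K$ also holds on the torus during a time $\theta$, if the speeds are $\lesssim1$. Indeed, each group of interacting particles then stays in a set of diameter $o(1)$, and the groups can be placed far apart in $\mathbb R^d$.

A *contact pair* is $I=\{z,w\}$ with $z=(x,v)$, $w=(x+\varepsilon\nu,v_*)$ and $b>0$. Its particles are moving apart. Put
$$dI=b\,dx\,dv\,dv_*\,d\nu,\qquad\mathfrak c(dI)=M(v)M(v_*)\,dI .$$
The measure $\mathfrak c$ is finite and symmetric in the two particles. Free flight $(I,s)\mapsto\Phi_sI$ locally carries $\varepsilon^{d-1}dI\,ds$ to Lebesgue measure on $\mathbb D^2$. By Liouville's theorem, the Jacobian is the same for the flow in the presence of further particles.

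Let $\chi_z(\omega)$ be the indicator that every centre of $\omega$ is at distance greater than $\varepsilon$ from that of $z$. Let $\chi_I=\chi_z\chi_w$. The postponement argument and the Jacobian above show that, $\mathfrak c\otimes\mathbb P$-almost everywhere, $\chi_I=1$ implies $\omega+I\in\mathcal R$.

### 2.3 The Gibbs measure

The definition of $\mathbb P$ gives the Georgii–Nguyen–Zessin formula [16]. For $\Psi\ge0$,
$$\mathbb E\sum_{Y\subset\omega}\Psi(Y,\omega-Y)=\int\lambda(dY)\,\mathbb E\big[\mathbf 1_{\omega+Y\text{ has no overlap}}\Psi(Y,\omega)\big]\le\int\lambda(dY)\,\mathbb E\,\Psi(Y,\omega). \tag{2.1}$$
It can be iterated for sums over two disjoint subsets.

Together with stationarity and the Jacobian above, it gives the standard formula for the collision rate (see [8] for the underlying flux representation of the flow):
$$\mathbb E\sum_{(s,I)}\Psi(s,I,\Phi_s\omega)=\frac{\alpha\mu}2\int ds\int\mathfrak c(dI)\,\mathbb E\big[\chi_I\Psi(s,I,\omega+I)\big]. \tag{2.2}$$
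The sum runs over collisions, $s$ being the time and $I$ the outgoing pair.

Put $\varepsilon'=\mu\operatorname{vol}\{|x|\le\varepsilon\}\lesssim\varepsilon$. By (2.1), $\mathbb P(\chi_z=0)\le\varepsilon'$. Write
$$D_zF(\omega)=F(\omega+z)-F(\omega),\qquad \bar F=F-\mathbb EF .$$
The next inequality is classical (see [13]); we include a proof.

**Lemma 2.1.** *For $F\in L^2(\mathbb P)$, $\ \operatorname{Var}F\le2\mu\int m(dz)\,\mathbb E[\chi_z|D_zF|^2]$.*

*Proof.* Let particles die at rate one. Propose births at rate $\mu\,m(dz)$, and accept them if $\chi_z=1$. By (2.1), this process is reversible for $\mathbb P$, with Dirichlet form $\mu\int m(dz)\mathbb E[\chi_z|D_zF|^2]$.

Couple two copies using the same proposals, and the same death times for common particles. Each discrepancy disappears at rate one and produces new ones at rate at most $\varepsilon'\le\frac12$. The number of particles is bounded for fixed $\varepsilon$. Hence the semigroup $P_t$ satisfies $\|P_t\bar F\|_\infty\le C_\varepsilon e^{-t/2}\|F\|_\infty$. By the spectral theorem and the density of bounded functions, the spectral gap is at least $\frac12$. ∎

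Two consequences are
$$\mathbb E\,\zeta_0(f)^2\le2\|f\|_2^2,\qquad\mathbb E\,\zeta_0(f)^{2k}\le C_k\|f\|_\infty^{2k}. \tag{2.3}$$
For the second, take $\|f\|_\infty=1$ and $X=\zeta_0(f)$. The lemma gives $\operatorname{Var}|X|^k\le2k^2\,\mathbb E(|X|+1)^{2k-2}$, and we conclude by induction on $k$.

By the lemma and Young's inequality, $\int f(z)\chi_z\,m(dz)$ has variance at most $2\varepsilon'^2\|f\|_2^2/\mu$. Hence (2.1) gives
$$\begin{aligned}\mathbb E[\zeta_0(f)F]&=\sqrt\mu\int f(z)\,\mathbb E[\chi_z\bar F(\omega+z)]\,m(dz)\\&=\sqrt\mu\int f(z)\,\mathbb E[\chi_zD_zF]\,m(dz)+\mathcal O\big(\varepsilon\|f\|_2\|F\|_{L^2(\mathbb P)}\big).\end{aligned} \tag{2.4}$$

### 2.4 Velocity weights

Define
$$W(z)=e^{|v|^2/8},\qquad W(Y)=\prod_{y\in Y}W(y),\qquad\Omega(z,w)=W(z)^2W(w)+W(z)W(w)^2 .$$
These depend only on velocities. The function $W^2M$ is integrable and at most $1$.

**Lemma 2.2.** *For $0<\beta<\frac12$,*
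$$\int b\,M(v_*)\big(e^{\beta|v'|^2}+e^{\beta|v_*'|^2}+e^{\beta|v_*|^2}\big)\,d\nu\,dv_*\le C_\beta e^{\beta|v|^2}.$$
*Also $\int b\,M(v_*)\,\Omega(v',v_*')\,d\nu\,dv_*\le CW(v)^2$.*

*Proof.* Let $U=|v_*-v|$, and let $\vartheta\in[0,\pi/2]$ be the angle between $\nu$ and $v_*-v$. Then $|v'-v|=U\cos\vartheta$ and $|v'-v_*|=U\sin\vartheta$. Confining $v'$ to a unit cube therefore confines $\vartheta$ to an interval of length $C/U$. The same holds for $v_*'$. Since $b\le U$, summing over cubes gives
$$\int b\,\big(e^{-\beta|v'|^2}+e^{-\beta|v_*'|^2}\big)\,d\nu\le C_\beta .$$
Both claims now follow from $|v'|^2+|v_*'|^2=|v|^2+|v_*|^2$. The term $e^{\beta|v_*|^2}$ contributes at most $C_\beta(1+|v|)$. ∎

## 3. Superposition

Suppose $\omega+z+w\in\mathcal R$. We say that $z$ and $w$ *interact in $\omega$ by time $t$* if, as a signed measure,
$$\Phi_s(\omega+z+w)-\Phi_s(\omega+z)-\Phi_s(\omega+w)+\Phi_s\omega\ne0\quad\text{for some }s\in[0,t].$$

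**Lemma 3.1.** *Let $\omega+B\in\mathcal R$. If no two points of $B$ interact in $\omega$ by time $t$, then*
$$\Phi_s(\omega+B)=\Phi_s\omega+\sum_{z\in B}\big(\Phi_s(\omega+z)-\Phi_s\omega\big),\qquad0\le s\le t .$$

*Proof.* Identify subsets $A\subset B$ with points of $\{0,1\}^B$. We show that $A\mapsto\Phi_s(\omega+A)$ is affine. This holds at $s=0$ and is preserved by free transport. The flows of the configurations $\omega+A$ have finitely many collision times in $[0,t]$, and we argue by induction over these times.

At such a time $s$, the occupation number $n_y(A)=\Phi_{s-}(\omega+A)(\{y\})$ of each $y\in\mathbb D$ is affine in $A$. The jump of $\Phi_s(\omega+A)$ is
$$\sum_{\{y,y_*\}}n_y(A)\,n_{y_*}(A)\,\big(\delta_{y'}+\delta_{y_*'}-\delta_y-\delta_{y_*}\big).$$
Here the sum is over pairs in incoming contact, $\delta_y$ is the Dirac mass, and primes denote outgoing states. This is a polynomial of degree at most two in $A$. Its quadratic coefficients are its second differences at $A=\emptyset$, which vanish by hypothesis. So the jump is affine. ∎

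## 4. One short time step

A *seed* $I$ is a single point or a contact pair. It is *slow* if its speeds are at most $V$. The *units* of $Y+I$ are the seed $I$ and the individual points of $Y$.

We call $Y$ an *$s$-cluster of $I$* if:

* $Y+I\in\mathcal R$, and all relative speeds in $Y+I$ are at most $2V$;
* the collisions during $(0,s]$ in the flow of $Y+I$, together with those in the flow of $Y$, connect all the units.

The empty cluster is allowed. The definition is invariant under Galilean motions of $Y+I$. The *outputs* at time $\tau$ are
$$B^+_\tau(I,Y)=\Phi_\tau(Y+I),\qquad B_\tau^-(I,Y)=\Phi_\tau Y,\qquad B_\tau=B_\tau^++B_\tau^- .$$
Two distinct points of $B_\tau^+$, or two distinct points of $B_\tau^-$, are *siblings*. By conservation of energy, outputs $z_1$ and siblings $z_1,z_2$ satisfy
$$W(z_1)\le W(I)W(Y),\qquad\Omega(z_1,z_2)\le2W(I)^2W(Y)^2. \tag{4.1}$$

For $1\le k\le k_0$, *slot $k$* is the interval $((k-1)\delta,k\delta]$. Let $\mathcal Q_k(I)$ be the set of $(k-1)\delta$-clusters of $I$ with at most $\gamma$ points for which neither flow has a collision in slot $k$. In particular, $\mathcal Q_1(I)$ contains no nonempty cluster.

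Let $\operatorname{Av}_k$ denote the average over $\tau\in((k-\frac12)\delta,k\delta]$. For $\phi\ge0$ on $\mathbb D^2$ put
$$\mathcal S\phi(I)=\sum_{k\le k_0}\operatorname{Av}_k\int_{\mathcal Q_k(I)}\lambda(dY)\sum_{(z_1,z_2)\text{ siblings at time }\tau}\phi(z_1,z_2).$$
Finally, for $s\ge0$ and $p\in\mathbb T^d$ put
$$\mathbf 1_{s,p}(z_1,z_2)=\mathbf 1\{|x_1-x_2+s(v_1-v_2)-p|\le\varrho\},$$
where the distance is taken on the torus.

### 4.1 Volume estimates

**Lemma 4.1.** *Split at most $C$ points of $\mathbb D$, with speeds $\lesssim1$, into $L$ blocks. Apply the Galilean motion $(q_j,u_j)$ to block $j$, where $|u_j|\lesssim1$. Let $\varepsilon\le s\le1$. Let $E$ be the set of $(q,u)$ for which the resulting configuration is in $\mathcal R$ and its collisions during $(0,s]$ connect all the blocks.*

*(i) For each $u$, the set $\{q:(q,u)\in E\}$ has measure $\lesssim(s/\mu)^{L-1}$.*

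*(ii) Let $L\ge2$, $p\in\mathbb T^d$, and let $s_*\in\mathbb R$ be at distance at least $\delta/2$ from $[0,s]$. The set of $(q,u)\in E$ satisfying*
$$|q_1-q_2+s_*(u_1-u_2)-p|\le\varrho \tag{4.2}$$
*has measure $\preceq\mu^{1-L}\varepsilon^d$.*

*Proof.* Go through the collisions chronologically, breaking ties arbitrarily. Retain the $L-1$ collisions that join two previously unconnected groups of blocks. Record the colliding particles, and the times rounded down to multiples of $\varepsilon$. There are at most $C(s/\varepsilon)^{L-1}$ records.

Fix a record. Suppose its $i$-th collision joins groups $G_i,G_i'$ and has rounded time $\sigma_i$. Until this collision, both groups move as isolated systems. This gives constraint $i$: in the isolated flows of $G_i$ and $G_i'$, two specified particles are at distance $\lesssim\varepsilon$ at time $\sigma_i$.

A Galilean motion of $G_i$ leaves every earlier constraint unchanged, because the blocks in an earlier constraint are all inside $G_i$ or all outside it. We can therefore remove the constraints from last to first, by averaging over translations of $G_i$. Each removal gives a factor $\lesssim\varepsilon^d$. This proves (i).

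For (ii), let $i_0$ be the step that joins blocks 1 and 2, with block 1 in $G_{i_0}$. Remove the later constraints as before; these translations preserve (4.2). Then integrate over the Galilean motions $(\tilde q,\tilde u)$ of $G_{i_0}$, where $|\tilde u|\lesssim1$. Constraint $i_0$ and (4.2) take the form
$$|\tilde q+\sigma_{i_0}\tilde u-p'|\lesssim\varepsilon,\qquad|\tilde q+s_*\tilde u-p''|\lesssim\varepsilon .$$
Thus $(s_*-\sigma_{i_0})\tilde u$ is prescribed modulo $\mathbb Z^d$ with precision $\lesssim\varepsilon$. This restricts $\tilde u$ to a set of measure $\lesssim\varepsilon^d\delta^{-d}$, and then $\tilde q$ to a set of measure $\lesssim\varepsilon^d$. Remove the earlier constraints as before. ∎

We apply this lemma to clusters in two stages. Let $Y$ be an $s$-cluster of $I$ with $n$ points. Designate one of the two flows as the *first* flow. Its collisions during $(0,s]$ partition the units into blocks with $n_1,\dots,n_L$ units, where $\sum n_j=n+1$. There are at most $C$ partitions when $n\le2\gamma$. For a given partition, two conditions must hold.

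* **(A)** Each block, taken in isolation, is connected by the first flow.
* **(B)** The second flow connects the blocks.

In the flow of $Y$ the seed takes no part in collisions. Condition (A) is invariant under separate Galilean motions of the blocks.

**Lemma 4.2.** *(i) For every seed $I$, $n\le2\gamma$ and $\varepsilon\le s\le1$, the integral of $W(Y)^2\lambda(dY)$ over the $n$-point $s$-clusters of $I$ is $\lesssim s^n$. In particular $\lambda(\mathcal Q_k(I))\le2$.*

*(ii) For $z\in\mathbb D$, $\tau$ in slot $k$, and $i\in\{1,2\}$,*
$$\int_{\mathcal Q_k(z)\setminus\{\emptyset\}}\lambda(dY)\sum_{z_1\in B_\tau}W(z_1)^i\le C\alpha\delta\,W(z)^i,\qquad\mathcal S\Omega(z)\le C\alpha\delta\,W(z)^2 .$$

*Proof.* (i) Fix the velocities. To estimate the measure of the allowed positions, we may assume by Galilean invariance that the speeds are $\lesssim1$, and we may average over translations of $I$.

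Take the flow of $Y+I$ first. By Lemma 4.1(i), averaging over translations of the blocks replaces (B) by a factor $\lesssim(s/\mu)^{L-1}$. By the same lemma, applied to the units of each block, (A) costs $\lesssim\prod_j(s/\mu)^{n_j-1}$. The total is $\lesssim(s/\mu)^n$. Multiply by $\mu^n$ and integrate $W^2M$ in each velocity.

(ii) By (i) and (4.1), clusters with at least two points contribute $\lesssim\delta^2$ times the stated power of $W(z)$.

If $Y=\{y\}$, there is exactly one collision, at a time $\sigma\le\theta$. In the collision parameters, $\lambda(dy)$ is bounded by $\alpha\,b\,M(v_*)\,d\sigma\,d\nu\,dv_*$. The outputs have velocities $v',v_*',v_*$, and the siblings have velocities $v',v_*'$. Lemma 2.2 concludes the proof. ∎

The next lemma says that the relative position of two siblings has an almost bounded density, whatever happened inside the cluster.

**Lemma 4.3.** *Uniformly in $s\ge0$, $p\in\mathbb T^d$ and $z\in\mathbb D$,*
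$$\mathcal S(\Omega\mathbf 1_{s,p})(z)\preceq\varepsilon^dW(z)^2,\qquad\int\mathcal S(\Omega\mathbf 1_{s,p})(I)\,\mathfrak c(dI)\preceq\varepsilon^d .$$

*Proof.* Let $\Sigma(I)$ be $\mathcal S\mathbf 1_{s,p}(I)$ with the Maxwellian factors of $\lambda$ replaced by $1$. By (4.1) and $W^2M\le1$, we have $\mathcal S(\Omega\mathbf 1_{s,p})(I)\le2W(I)^2\Sigma(I)$.

The function $\Sigma$ is Galilean invariant. It therefore suffices to prove $\int\Sigma\,dI\preceq\varepsilon^d$, where the first particle of the seed has speed at most $1$, and $dI=dz$ for a one-point seed. All speeds are now $\lesssim1$.

Fix $k$, $n=|Y|$, the flow containing the siblings, and their labels. Take that flow first, and fix the partition into blocks. We must bound the measure of the allowed $(I,Y)$, averaged in $\tau$, by $\mathcal O(\mu^{-n}\varepsilon^d)$.

Describe each block by the state $(q_j,u_j)$ of its first particle and by its *shape*, meaning the relative coordinates. The measure factorizes as $dq_j\,du_j$ times a measure on shapes. Include in (A) that the block has no collision in slot $k$. By Lemma 4.1(i), the shapes of block $j$ satisfying (A) have measure $\lesssim\mu^{1-n_j}$.

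*Case 1: the siblings lie in different blocks, say 1 and 2.* For fixed shapes and $\tau$, the condition $\mathbf 1_{s,p}=1$ has the form (4.2) with
$$s_*=\tau+s\ge(k-1)\delta+\delta/2 .$$
By Lemma 4.1(ii), this condition and (B) together cost $\preceq\mu^{1-L}\varepsilon^d$. Integration over the shapes gives $\mathcal O(\mu^{-n}\varepsilon^d)$.

*Case 2: both siblings lie in block 1.* Translations of the blocks preserve $\mathbf 1_{s,p}$, so (B) costs $\lesssim\mu^{1-L}$. It remains to show that, for block 1, condition (A) and $\mathbf 1_{s,p}=1$ together cost $\preceq\mu^{1-n_1}\varepsilon^d$.

Let $Z$ be the state of this block at time $\tau-\delta/2$ in the first flow. The backward flow of $Z$ connects all its particles within time $\theta$. There is no collision in slot $k$, so the sibling condition is $\mathbf 1_{s+\delta/2,p}=1$ for two points of $Z$.

Reverse the velocities, and apply Lemma 4.1(ii) with one-point blocks and $s_*=-(s+\delta/2)$. If the block has $n'$ particles, the set of possible $Z$ has Lebesgue measure $\preceq\mu^{1-n'}\varepsilon^d$.

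If the block contains no contact seed, then $n'=n_1$, and Liouville's theorem gives the claim for each $\tau$.

If it contains a contact seed, then $n'=n_1+1$. The map from the initial data and $\tau$ to $Z$ has Jacobian $\varepsilon^{d-1}$. It is at most $K$-to-one, since distinct preimages correspond to distinct collisions in the backward trajectory of $Z$. The averaged measure is therefore
$$\preceq\frac{2K}{\delta}\,\varepsilon^{1-d}\mu^{-n_1}\varepsilon^d\preceq\mu^{1-n_1}\varepsilon^d. \qquad ∎$$

### 4.2 Separating the clusters from the gas

**Lemma 4.4.** *Consider one slow seed $I_1$, or two slow one-point seeds $I_1,I_2$. Outside an event of probability at most $1/\mu$, the following holds whenever $\omega+\sum I_i\in\mathcal R$. There are disjoint sets $Y_i\subset\omega$, each with at most $\gamma$ points, satisfying one of two alternatives.*

**(M)** *There are two seeds. For some $\sigma\in(0,\theta]$, each $Y_i$ is a $\sigma$-cluster of $I_i$, and a particle of $B_\sigma(I_1,Y_1)$ touches a particle of $B_\sigma(I_2,Y_2)$.*

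**(Q)** *There is $k\le k_0$ such that $Y_i\in\mathcal Q_k(I_i)$ for each $i$, with $k=1$ if all $Y_i$ are empty. For every set $A$ of seed indices and every $s\le k\delta$,*
$$\Phi_s\Big(\omega+\sum_{i\in A}I_i\Big)=\Phi_s\Big(\omega-\sum_iY_i\Big)+\sum_{i\in A}B_s^+(I_i,Y_i)+\sum_{i\notin A}B_s^-(I_i,Y_i). \tag{4.3}$$

*Proof.* Discard the event that $\omega$ has a speed larger than $V$. By (2.1), its probability is smaller than any power of $\varepsilon$.

Run the two or four flows on the left of (4.3). Form a multigraph whose vertices are the seeds and the points of $\omega$. Add an edge for every collision during $(0,\theta]$ in any of the flows, one at a time and chronologically. Stop just before an edge would connect the two seeds, if that happens.

At every stage, each component has so far moved as an isolated system in each flow. Thus a component containing a seed consists of that seed and a cluster of it. A component without a seed consists of a point $y\in\omega$ and a cluster of $y$.

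If some component acquires more than $\gamma$ points of $\omega$, the first such component has at most $2\gamma$. By (2.1) and Lemma 4.2(i), this has probability $\lesssim\mu\theta^\gamma\lesssim\varepsilon^{d+1}$. Discard this event too.

If the construction was stopped, the components of the seeds satisfy (M).

Otherwise, the final components of the seeds carry at most $4K<k_0$ collisions in their isolated flows. So there is a first slot $k\le k_0$ in which no edge touching a current seed component is added. The seed components at time $(k-1)\delta$ define sets $Y_i\in\mathcal Q_k(I_i)$ satisfying (4.3). If all $Y_i$ are empty, then no seed has collided, since an isolated slow contact pair cannot collide again within time $\theta$. Hence $k=1$. ∎

## 5. The effect of inserting particles

Put $J=\lceil2T/\delta\rceil\lesssim1/\delta$, and define
$$r_j(z,w)=\mathbb P\big(\omega+z+w\in\mathcal R,\ \text{and }z,w\text{ interact in }\omega\text{ by time }j\delta/2\big),\qquad r=r_J .$$

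**Proposition 5.1.** *For slow $z$, $\ \mathcal Sr(z)\preceq\mu^{-1}W(z)^2$. For contact pairs $I=\{z,w\}$,*
$$\int_{I\text{ slow}}\mathcal Sr(I)\,\mathfrak c(dI)\preceq\mu^{-1},\qquad\int r(z,w)\,\mathfrak c(dI)\preceq\varepsilon .$$

*Proof.* **Step 1: a closed inequality.** Let $z,w$ be slow, and apply Lemma 4.4 to these two one-point seeds.

We first bound the probability of (M). Let $\mathbb G=\varepsilon\mathbb N\cap[\varepsilon,2\theta]$. Let $H_0(z,w)$ be the indicator that the relative speed is at most $2V$ and that the free flights of $z,w$ come into contact during $(0,\theta]$. Then
$$H_0\le\sum_{s\in\mathbb G}\mathbf 1_{s,0}. \tag{5.1}$$
For $s\in\mathbb G$ define
$$H_s(z,w)=\iint\lambda(dY_1)\lambda(dY_2)\sum_{z_1\in B_s(z,Y_1)}\ \sum_{z_2\in B_s(w,Y_2)}\mathbf 1\{|x_1-x_2|\le\varrho\}.$$
The integral is over $s$-clusters of $z$ and of $w$, with at most $\gamma$ points each and not both empty. Round the time $\sigma$ in (M) up to $\mathbb G$ and use (2.1). This bounds the probability of (M) by
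$$H=H_0+\sum_{s\in\mathbb G}H_s .$$

Now suppose (Q) holds. Take any $\tau$ in the second half of slot $k$, and put $\xi=\Phi_\tau(\omega-Y_1-Y_2)$. By (4.3), $z$ and $w$ do not interact by time $\tau$. At that time, the four flows are in the states
$$\xi+B_\tau^{\pm}(z,Y_1)+B_\tau^{\pm}(w,Y_2)\in\mathcal R,$$
with the two signs chosen independently.

Suppose that in each of these four states no two of the added points interact in $\xi$ by time $j\delta/2$. By Lemma 3.1, the alternating sum of the four flows then vanishes until time $\tau+j\delta/2\ge(j+1)\delta/2$.

Consequently, if $z,w$ interact by time $(j+1)\delta/2$, two outputs interact in $\xi$ by time $j\delta/2$. They are either siblings, or one output of each seed.

Sum over $k,Y_1,Y_2$ and the pair of outputs, average in $\tau$, and apply (2.1). This replaces $\omega-Y_1-Y_2$ by a configuration of law $\mathbb P$. By invariance, $\xi$ then has law $\mathbb P$ as well. We obtain
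$$r_{j+1}\le\mu^{-1}\Omega+H+\mathcal Pr_j,\qquad r_0=0,\qquad\mathcal P=\mathcal P_\times+\mathcal P_{\rm sib}, \tag{5.2}$$
where
$$\mathcal P_\times\phi(z,w)=\sum_{k\le k_0}\operatorname{Av}_k\iint'_{\mathcal Q_k(z)\times\mathcal Q_k(w)}\lambda(dY_1)\lambda(dY_2)\sum_{z_1\in B_\tau(z,Y_1)}\ \sum_{z_2\in B_\tau(w,Y_2)}\phi(z_1,z_2),$$
$$\mathcal P_{\rm sib}\phi(z,w)=2\cdot\mathbf 1_{\{z,w\text{ slow}\}}\big(\mathcal S\phi(z)+\mathcal S\phi(w)\big).$$
The prime means that $Y_1=Y_2=\emptyset$ is omitted for $k\ge2$. The factor 2 bounds the integral over the other cluster.

If $z$ or $w$ is not slow, then $\Omega(z,w)\ge\mu$. So (5.2) holds on all of $\mathbb D^2$.

By Lemma 4.2(ii), $\mathcal P\Omega\le(1+C\alpha\delta)\Omega$. Our choice of $c$ then gives
$$\sum_{j<J}\mathcal P^j\Omega\preceq\Omega. \tag{5.3}$$
Put $\Lambda=\sum_{j<J}\mathcal P_\times^jH$. Iterate (5.2), and split each product of operators at its rightmost factor $\mathcal P_{\rm sib}$. This yields
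$$r\le\Lambda+\sum_{j<J}\mathcal P^j\big(\mu^{-1}\Omega+\mathcal P_{\rm sib}\Lambda\big). \tag{5.4}$$

**Step 2: the form of $\Lambda$.** We claim that there is a positive measure $\pi$ on $[\varepsilon,\infty)\times\mathbb T^d$ such that
$$\pi([\varepsilon,\sigma]\times\mathbb T^d)\preceq\varepsilon^{-1}\min(\sigma^2,1)\qquad(\sigma\ge\varepsilon), \tag{5.5}$$
and, on pairs whose speeds are at most $V^2$,
$$\Lambda\le H_0+\Omega\int\mathbf 1_{s,p}\,\pi(ds\,dp). \tag{5.6}$$

Expand $\Lambda-H_0$, using (5.1) in the terms with $j\ge1$. The result is an integral over *histories*. A history specifies the durations of the steps, a chain of clusters and selected outputs starting from $z$, and another such chain starting from $w$. Let $s$ be its total duration. The integrand is the indicator that the two final outputs are within distance $\varrho$.

Write $z=(x_z,v_z)$ and $w=(x_w,v_w)$. Describe the first chain in the moving frame $x_z+tv_z$, and the second in the moving frame $x_w+tv_w$. Clusters are Galilean invariant, and the only geometric condition linking the chains is the final indicator. Hence, in these coordinates, the set of histories and its Lebesgue measure do not depend on $(z,w)$.

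The final indicator becomes $\mathbf 1_{s,p}(z,w)$, where $p$ depends only on the history. Each Maxwellian factor becomes $M(v_z+\tilde v)$ or $M(v_w+\tilde v)$, where $\tilde v$ is a coordinate of the history. Pushing forward to $(s,p)$ gives measures $\pi_{v_z,v_w}$ such that
$$\Lambda(z,w)\le H_0(z,w)+\int\mathbf 1_{s,p}(z,w)\,\pi_{v_z,v_w}(ds\,dp).$$

We estimate their masses. By Lemma 4.2(i), the term $H_s$ with $j=0$ has mass $\lesssim s$. The terms with $j=0$ and $s\le\sigma$ thus have total mass $\lesssim\varepsilon^{-1}\min(\sigma^2,1)$. The terms with $j\ge1$ have $s\ge\delta/2$, and their total mass is
$$\lesssim\varepsilon^{-1}\sum_{j<J}\mathcal P_\times^j1\preceq\varepsilon^{-1}\Omega$$
by (5.3). Therefore $\pi_{v_z,v_w}/\Omega(v_z,v_w)$ satisfies (5.5).

It remains to remove the dependence on the velocities. A history has at most $2\gamma J$ Maxwellian factors, and $|\tilde v|\le CVJ$ in each. If $|v_z|,|v_w|\le V^2$, changing $v_z,v_w$ by at most $\delta^3$ changes the logarithm of their product by $\lesssim J^2\delta^3\lesssim\delta$. So $\pi_{v_z,v_w}$ and $\Omega$ each change by a factor at most 2.

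Take a $\delta^3$-net $\mathcal N$ of $\{|v|\le V^2\}$ with $\preceq1$ points. Then
$$\pi=4\sum_{v_1,v_2\in\mathcal N}\frac{\pi_{v_1,v_2}}{\Omega(v_1,v_2)}$$
satisfies (5.5) and (5.6).

**Step 3: conclusion.** The outputs of a slow seed have speeds at most $CV\le V^2$. On such pairs, (5.1), (5.5) and (5.6) bound $\Lambda$ by a mixture of the functions $\Omega\mathbf 1_{s,p}$ with total mass $\preceq1/\varepsilon$. Lemma 4.3 gives
$$\mathcal S\Lambda(z)\preceq\mu^{-1}W(z)^2\quad(z\text{ slow}),\qquad\int_{I\text{ slow}}\mathcal S\Lambda\,d\mathfrak c\preceq\mu^{-1}. \tag{5.7}$$
In particular $\mathcal P_{\rm sib}\Lambda\preceq\mu^{-1}\Omega$. By (5.3) and (5.4),
$$r\le\Lambda+\mathcal O(\mu^{-1})\,\Omega. \tag{5.8}$$
By (4.1) and Lemma 4.2(i), $\mathcal S\Omega(I)\lesssim W(I)^2$ for every seed. The first two assertions follow from (5.7) and (5.8).

For the last assertion, contact pairs that are not slow have $\mathfrak c$-measure at most $1/\mu$. For a slow contact pair, $H_0=0$. Integration in the relative velocity gives
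$$\int_{I\text{ slow}}\Omega\,\mathbf 1_{s,p}\,d\mathfrak c\lesssim\varepsilon^d(1+s^{-d}).$$
By (5.5) and a dyadic decomposition,
$$\int\varepsilon^d(1+s^{-d})\,d\pi\preceq\varepsilon^{d-1}\Big(1+\sum_{i\ge0:\ 2^i\varepsilon\le1}(2^i\varepsilon)^{2-d}\Big)\lesssim\varepsilon .$$
Now use (5.6) and (5.8). ∎

For a seed $I$ with $\omega+I\in\mathcal R$, define the size of its perturbation by
$$N_t(I;\omega)=\sup_{0\le s\le t}\|\Phi_s(\omega+I)-\Phi_s\omega\|_{\rm TV}.$$
The norm counts the points of the symmetric difference. Set $N_t=0$ if $\omega+I\notin\mathcal R$.

**Proposition 5.2.** *For every $z\in\mathbb D$, and for contact pairs $I$,*
$$\mathbb P\big(N_T(z;\omega)>1/\delta\big)\preceq\mu^{-1}W(z)^2,\qquad\int\mathbb P\big(N_T(I;\omega)>1/\delta\big)\,\mathfrak c(dI)\preceq\mu^{-1}.$$

*Proof.* Put
$$\psi_j(I)=\mathbb E\min\big(1,\ \mu^{-1}N_{j\delta/2}(I;\omega)^{d/a}\big).$$
Since $\delta^{-d/a}\ge\mu$, the probabilities in the statement are at most $\psi_J$.

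Apply Lemma 4.4 to one slow seed. Take $\tau$ in the second half of slot $k$, and put $\xi=\Phi_\tau(\omega-Y)$. If no siblings interact in $\xi$ by time $j\delta/2$, Lemma 3.1 applies to both $B_\tau^+$ and $B_\tau^-$. It gives
$$N_{(j+1)\delta/2}(I;\omega)\le\sum_{z_1\in B_\tau}N_{j\delta/2}(z_1;\xi).$$
Times before $\tau$ are covered by (4.3), because every summand is at least one. Using (2.1) and invariance as before, we get for $j<J$
$$\psi_{j+1}(I)\le\mu^{-1}+\mathcal Sr(I)+\sum_{k\le k_0}\operatorname{Av}_k\int'_{\mathcal Q_k(I)}\lambda(dY)\,|B_\tau|^{d/a}\sum_{z_1\in B_\tau}\psi_j(z_1). \tag{5.9}$$
The prime omits $Y=\emptyset$ for $k\ge2$.

Let $A_j=\sup_z\psi_j(z)/W(z)^2$, so that $A_0\le1/\mu$. For a one-point seed, $|B_\tau|=1$ when $Y=\emptyset$, and $|B_\tau|\le2\gamma+1$ always. If $z$ is not slow, then $\psi_j(z)\le1\le\mu^{-1}W(z)^2$. Proposition 5.1 and Lemma 4.2(ii) therefore give
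$$A_{j+1}\le(1+C\alpha\delta)A_j+\mathcal O(\mu^{-1}).$$
Hence $A_j\preceq\mu^{-1}$ for $j\le J$, which proves the first assertion.

Insert this bound into (5.9) for a slow contact pair. By (4.1) and Lemma 4.2(i), the last term is $\preceq\mu^{-1}W(I)^2$. Integrate against $\mathfrak c$ and use Proposition 5.1. The pairs that are not slow contribute at most $1/\mu$. ∎

## 6. Molecular chaos at the scale of fluctuations

Call $f:\mathbb D\to\mathbb R$ *tame* if its supremum norm and its Lipschitz constant in $x$ are $\preceq1$. Call an observable $F(\omega)$ *tame* if
$$F=\varphi(X),\qquad X=\sum_j\zeta_{t_j}(g_j),$$
where $t_j\in[0,T]$, the $g_j$ are real with $\sum_j\|g_j\|_\infty\preceq1$, and $\varphi:\mathbb R\to\mathbb C$ satisfies $\|\varphi\|_{C^2}\preceq1$.

For a contact pair put
$$\Delta f(I)=f(x,v')+f(x+\varepsilon\nu,v_*')-f(x,v)-f(x+\varepsilon\nu,v_*).$$

**Proposition 6.1.** *If $f$ and $F$ are tame, then*
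$$\frac{\sqrt\mu}2\int\mathfrak c(dI)\,\Delta f(I)\,\mathbb E[\chi_I\bar F(\omega+I)]=\mathbb E[\zeta_0(\mathcal Cf)F]+\mathcal O(\varepsilon^\kappa), \tag{6.1}$$
$$\int\mathfrak c(dI)\,\mathbb E\big|\chi_IF(\omega+I)-F(\omega)\big|\preceq\varepsilon^\kappa. \tag{6.2}$$

*Proof.* Write $I=\{z,w\}$ and work under $\mathfrak c\otimes\mathbb P$. By Proposition 5.2, outside a set of measure $\preceq1/\mu$, the sizes $N_T$ for the three seeds $z,w,I$ are at most $1/\delta$. There, each admissible insertion changes $X$ and $F$ by $\mathcal O(\mu^{-1/2})$. On the exceptional set we use $|F|\preceq1$. Since $\mathbb P(\chi_I=0)\le2\varepsilon'$, this proves (6.2).

Checking the four values of $(\chi_z,\chi_w)$ gives the identity
$$\begin{aligned}&\chi_I\bar F(\omega+I)-\chi_z\bar F(\omega+z)-\chi_w\bar F(\omega+w)+\bar F(\omega)\\&\quad=\chi_ID_zD_wF-\chi_z(1-\chi_w)D_zF-\chi_w(1-\chi_z)D_wF+(1-\chi_z)(1-\chi_w)\bar F .\end{aligned} \tag{6.3}$$

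Consider the first term on the right, outside the exceptional set. If $z,w$ do not interact by time $T$, then $D_zD_wX=0$, and so
$$|D_zD_wF|\le\|\varphi''\|_\infty|D_zX|\,|D_wX|\preceq\mu^{-1}.$$
By Proposition 5.1, they interact on a set of measure $\preceq\varepsilon$, and there $|D_zD_wF|\preceq\mu^{-1/2}$.

The second and third terms are supported on sets of measure $\lesssim\varepsilon$, and are $\mathcal O(\mu^{-1/2})$ outside the exceptional set. So each of the first three terms has $L^1$ norm $\preceq\mu^{-1}+\varepsilon\mu^{-1/2}$.

For the fourth term put
$$U(\omega)=\int\mathfrak c(dI)\,\Delta f(I)(1-\chi_z)(1-\chi_w).$$
Inserting a particle changes the integrand only when $x$ is within $2\varepsilon$ of that particle. Hence $|D_yU|\preceq\varepsilon^d$, and Lemma 2.1 gives
$$|\mathbb E[U\bar F]|\preceq\sqrt\mu\,\varepsilon^d\lesssim\varepsilon\mu^{-1/2}.$$

Let $\Theta(z)=\mathbb E[\chi_z\bar F(\omega+z)]$. Since $\mathbb E\bar F=0$, (6.3) shows that the left side of (6.1) equals
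$$\frac{\sqrt\mu}2\int\mathfrak c(dI)\,\Delta f(I)\big(\Theta(z)+\Theta(w)\big)+\mathcal O(\varepsilon^\kappa).$$
Put $\mathcal C_\varepsilon f(z)=\int b\,M(v_*)\Delta f\,d\nu\,dv_*$. By symmetry and the first line of (2.4), the main term is
$$\sqrt\mu\int\Theta\,\mathcal C_\varepsilon f\,dm=\mathbb E[\zeta_0(\mathcal C_\varepsilon f)F].$$
Finally $\|\mathcal C_\varepsilon f-\mathcal Cf\|_2\preceq\varepsilon$, because $f$ is Lipschitz in $x$. We conclude by (2.3). ∎

## 7. Proofs of the theorems

### 7.1 Test functions

Let $\|g\|_{**}\le1$ and $\beta=a/8$. Write the Duhamel series for $e^{s\mathcal L}g$ around free transport damped by the term $-g(x,v)$ of the collision integral. Lemma 2.2 bounds each remaining collision operator, and gives
$$|e^{s\mathcal L}g(x,v)|\le Ce^{C\alpha s}e^{\beta|v|^2}.$$
Since $\mathcal L$ commutes with translations, the Lipschitz constant in $x$ obeys the same bound. The series defines a solution that is absolutely continuous along every free trajectory.

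Put $R^2=8|\log\varepsilon|$, and let a tilde denote multiplication by $\mathbf 1_{|v|\le R}$. Set
$$f_s=\widetilde{e^{s\mathcal L}g},\qquad\dot f_s=(\partial_s+v\cdot\nabla_x)f_s .$$
We have $e^{\beta R^2}=1/\delta$, $\ \mathbf 1_{|v|>R}\le\varepsilon e^{|v|^2/8}$, and $\beta+\frac18<\frac14$. Using Lemma 2.2 again, we find for $s\le T$ that $f_s$ is tame, that $\dot f_s$ is bounded, and that
$$\|f_s-e^{s\mathcal L}g\|_2+\|\dot f_s-\alpha\mathcal Cf_s\|_2\preceq\varepsilon. \tag{7.1}$$

At a collision with outgoing pair $I$, the process $s\mapsto\zeta_s(f_s)$ jumps by $-\mu^{-1/2}\Delta f_s(I)$. Between collisions its derivative is
$$\zeta_s(\dot f_s)+\frac{\alpha\sqrt\mu}2\int\mathfrak c(dI)\,\Delta f_s(I)\,\mathbb E\chi_I. \tag{7.2}$$
The last term comes from differentiating the centering by means of (2.2). The expectations differentiated below are absolutely continuous in $s$, also by (2.2).

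### 7.2 Proof of Theorem 1

Assume $\|g\|_{**},\|h\|_*\le1$ and $t\le T$. Then $\|\tilde h\|_\infty\le1/\delta$ and $\|h-\tilde h\|_2\le C\varepsilon$.

Choose $\varphi$ with $\varphi(x)=x$ for $|x|\le\delta^{-2}$, with $|\varphi(x)|\le|x|$, and with $\|\varphi\|_{C^2}\preceq1$. Put $F=\varphi(\zeta_t(\tilde h))$. By (2.3) with $k$ large,
$$\|F-\zeta_t(h)\|_{L^2(\mathbb P)}\preceq\varepsilon .$$

For $s\le t$ we have $F=F_s\circ\Phi_s$, where $F_s=\varphi(\zeta_{t-s}(\tilde h))$ is tame. By (7.2), (2.2) and stationarity,
$$\frac d{ds}\mathbb E[\zeta_s(f_s)F]=\mathbb E[\zeta_0(\dot f_s)F_s]-\frac{\alpha\sqrt\mu}2\int\mathfrak c(dI)\,\Delta f_s\,\mathbb E[\chi_I\bar F_s(\omega+I)].$$
By (6.1), the right side is $\mathbb E[\zeta_0(\dot f_s-\alpha\mathcal Cf_s)F_s]+\mathcal O(\varepsilon^\kappa)$. By (7.1) and (2.3), it is $\mathcal O(\varepsilon^\kappa)$. Integrating over $[0,t]$ gives
$$\mathbb E[\zeta_0(g)\zeta_t(h)]=\mathbb E[\zeta_0(f_t)\zeta_0(h)]+\mathcal O(\varepsilon^\kappa).$$
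By (2.4), the expectation on the right is $\langle f_t,h\rangle+\mathcal O(\varepsilon)$. By (7.1), this equals $\langle e^{t\mathcal L}g,h\rangle+\mathcal O(\varepsilon)$. This proves the quantitative statement.

Both terms in (1.1) are bilinear forms on $L^2(m)$ of norm at most 2, uniformly in $\varepsilon,\alpha,t$. The statement for $g,h\in L^2(m)$ follows by density, taking $\eta=\frac14$. ∎

### 7.3 Proof of Theorem 2

For $t_1\le s\le t_\ell$ put
$$f_s=\sum_{t_j\le s}\widetilde{e^{(s-t_j)\mathcal L}g_j},\qquad X_s=\zeta_s(f_s)+\sum_{t_j>s}\zeta_{t_j}(\tilde g_j),\qquad\phi(s)=\mathbb Ee^{iX_s}.$$
By linearity, the estimates of Section 7.1 apply between consecutive times $t_j$. The function $\phi$ is continuous at each $t_j$. Up to $\mathcal O(\varepsilon)$, $\phi(t_1)$ is the characteristic function in the theorem.

Write $e^{iX_s}=F_s\circ\Phi_s$, with $F_s$ tame. At a collision, $e^{iX_s}$ jumps by $e^{iX_s}(1-e^{i\Delta f_s/\sqrt\mu})$, where $X_s$ is the value after the collision. Expand the last exponential to second order, and use (7.2) and (2.2):
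$$\begin{aligned}\phi'(s)={}&i\,\mathbb E[\zeta_0(\dot f_s)F_s]-\frac{i\alpha\sqrt\mu}2\int\mathfrak c(dI)\,\Delta f_s\,\mathbb E[\chi_I\bar F_s(\omega+I)]\\&+\frac\alpha4\int\mathfrak c(dI)\,(\Delta f_s)^2\,\mathbb E[\chi_IF_s(\omega+I)]+\mathcal O(\mu^{-1/2}).\end{aligned}$$
The first line is $\mathcal O(\varepsilon^\kappa)$ by (6.1) and (7.1). By (6.2),
$$\phi'(s)=\mathcal D(s)\phi(s)+\mathcal O(\varepsilon^\kappa),\qquad\mathcal D(s)=\frac\alpha4\int(\Delta f_s)^2\,d\mathfrak c\ge0 .$$
Since $\mathcal D\ge0$, it follows that
$$\phi(t_1)=\exp\Big(-\int_{t_1}^{t_\ell}\mathcal D\Big)\,\phi(t_\ell)+\mathcal O(\varepsilon^\kappa). \tag{7.3}$$

For tame $f$ and $0\le u\le1$, apply (2.4) with $F=e^{iu\zeta_0(f)}$. This gives
$$\frac d{du}\mathbb Ee^{iu\zeta_0(f)}=-u\|f\|_2^2\,\mathbb Ee^{iu\zeta_0(f)}+\mathcal O(\varepsilon^\kappa).$$
Hence $\phi(t_\ell)=\exp(-\frac12\|f_{t_\ell}\|_2^2)+\mathcal O(\varepsilon^\kappa)$.

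Between the times $t_j$, the usual symmetrization of the collision integral, the Lipschitz bound in $x$, and (7.1) give
$$\mathcal D(s)=-\alpha\langle f_s,\mathcal Cf_s\rangle+\mathcal O(\varepsilon)=-\frac12\frac d{ds}\|f_s\|_2^2+\mathcal O(\varepsilon).$$
Put $f_{t_1-}=0$, so that $f_{t_j}=f_{t_j-}+\tilde g_j$ for every $j$. Then
$$\begin{aligned}\int_{t_1}^{t_\ell}\mathcal D+\frac12\|f_{t_\ell}\|_2^2&=\frac12\sum_j\big(\|f_{t_j}\|_2^2-\|f_{t_j-}\|_2^2\big)+\mathcal O(\varepsilon)\\&=\frac12\sum_j\|g_j\|_2^2+\sum_{j<k}\langle e^{(t_k-t_j)\mathcal L}g_j,g_k\rangle+\mathcal O(\varepsilon).\end{aligned}$$
Substituting into (7.3) proves the theorem. ∎

### 7.4 Sharpness of the exponent

Let $g=h$ be one component of the velocity. Conservation of momentum gives $\langle e^{t\mathcal L}g,g\rangle=1$ and $\zeta_t(g)=\zeta_0(g)$. Given the positions, the velocities are independent standard Gaussians. So, by (2.1) and translation invariance,
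$$\mathbb E[\zeta_0(g)\zeta_t(g)]=\mu^{-1}\mathbb E|\omega|=\mathbb E\chi_z .$$
The expected number of centres in a ball of radius $\varepsilon$ is $\varepsilon'\mathbb E\chi_z\ge\varepsilon'/2$. Such a ball contains at most $3^d$ centres. Hence $1-\mathbb E\chi_z\ge3^{-d}\varepsilon'/2$.

For this pair of test functions, the error in Theorem 1 is therefore at least a dimensional constant times $\alpha\varepsilon$, at every time.
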